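\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{On Fourier frames for Bernoulli convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $\theta>2$, let $\mu_\theta$ be the Bernoulli convolution with contraction ratio $1/\theta$. We prove that if $\theta$ is not an algebraic unit, then $L^2(\mu_\theta)$ has a Fourier frame if and only if no power of $\theta$ is an odd integer. Among units there is a second obstruction: no frame exists if a power of $\theta$ is a quadratic unit. This completes the classification for $\theta$ of degree at most two. Frames do exist for all Salem numbers $\theta\ge4$, and for some Pisot units of each degree $d\ge3$.
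\end{abstract}

\tableofcontents

\section{\bf Introduction}

Let $\mu$ be a compactly supported Borel probability measure on $\R$. Write $e(u)=e^{2\pi iu}$ and $e_\lambda(x)=e(\lambda x)$. A countable set $\Lambda\subset\R$ gives a {\it Fourier frame} if there are $A,B>0$ such that
\begin{equation}\label{frame}
A\|f\|^2\le\sum_{\lambda\in\Lambda}|\langle f,e_\lambda\rangle|^2\le B\|f\|^2,\qquad f\in L^2(\mu).
\end{equation}
In this case $\mu$ is called {\it F-spectral}. It is {\it spectral} if the $e_\lambda$ can be chosen to form an orthonormal basis. Singular spectral measures were discovered by Jorgensen and Pedersen \cite{JP}, and among self-similar measures they have turned out to be rare. After the work of Hu and Lau \cite{HuL}, Dai \cite{D} showed that a Bernoulli convolution is spectral only when its ratio is the reciprocal of an even integer. Dai, He and Lau \cite{DHL} obtained the corresponding theorem for $N$ consecutive digits, and Lu \cite{Lu} recently proved that the reciprocal of the ratio must be an integer for every integer digit set.

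Frames are much harder to exclude, because \eqref{frame} imposes no equation on $\Lambda$. Strichartz \cite{S} asked whether the middle-third Cantor measure is F-spectral, and \cite{DHL} closes with the same problem for all odd bases. Dutkay and Lai \cite{DL} showed that unequal weights rule out frames in the absence of overlap, while Lai and Wang \cite{LW} constructed non-spectral F-spectral measures of Moran type. In 2026 de Dios Pont, Liehr and Taylor \cite{PLT} proved that odd bases admit no frame. Independently, Fu, Song and Wang \cite{FSW} proved this whenever a power of the base is an odd integer. Further necessary conditions, for consecutive digits and in terms of entropy, are given in \cite{FW,WT,W}.

\medskip

In this paper we ask which contraction ratios do admit a frame. For $\theta>2$ let $\mu_\theta$ be the probability measure satisfying
$$
\mu_\theta(\cdot)=\tfrac12\mu_\theta(\theta\,\cdot)+\tfrac12\mu_\theta(\theta\cdot-1).
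$$
It is the measure $\mu_{1/\theta,2}$ of \cite{DHL}. By a power of $\theta$ we always mean $\theta^m$ with $m\ge1$ an integer. Our main results are the following two theorems.

\begin{theo}\label{main}
Suppose that $\theta>2$ is not an algebraic unit. Then $\mu_\theta$ is F-spectral if and only if no power of $\theta$ is an odd integer.
\end{theo}

\begin{theo}\label{quad}
If $\theta>2$ and some power of $\theta$ is a quadratic unit, then $\mu_\theta$ is not F-spectral.
\end{theo}

The necessity in Theorem \ref{main} is the result of \cite{PLT,FSW}. The main difficulty in the sufficiency lies with algebraic integers of odd norm. Modulo $2$ these behave like the odd integers, and one might expect the known obstruction to extend to them. Theorem \ref{main} shows that it does not. Theorem \ref{quad} shows that there is a different obstruction, which applies for example to $1+\sqrt2$, $(3+\sqrt5)/2$ and $\sqrt2+\sqrt3$.

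\begin{coro}
Let $\theta>2$ be a quadratic irrational. Then $\mu_\theta$ is F-spectral if and only if $\theta$ is not a unit and $\theta^2$ is not an odd integer.
\end{coro}

Thus the larger root of $x^2-5x+3$ admits a frame and the larger root of $x^2-5x+1$ does not, although both are Pisot numbers and the two polynomials agree modulo $2$.

Being a unit is not in itself an obstruction. Call $\theta$ {\it resonant} if
\begin{equation}\label{res}
p(\theta)+q(\theta^{-1})\in\Z
\end{equation}
for some $p,q\in x\Z[x]$ with $q\ne0$, where the coefficients of $p$ have modulus at most $1$ and those of $q$ have modulus at most $2$.

\begin{theo}\label{nonres}
If $\theta>2$ is not resonant and no power of $\theta$ is an integer, then $\mu_\theta$ is F-spectral.
\end{theo}

This covers all Salem numbers $\theta\ge4$, and some Pisot units of each degree $d\ge3$ (Corollary \ref{units}). Our results do not decide the resonant units that have no quadratic power.

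\medskip

The sufficiency in Theorem \ref{main} is proved in three cases:

\vspace{0.1cm}
\ \ (i) \ no power of $\theta$ is an integer, and $\theta$ is not an algebraic integer of norm $\pm1$ or $\pm2$ (Theorem \ref{nonres} and Lemma \ref{check});

\vspace{0.1cm}
\ (ii) \ a power of $\theta$ is an even integer (Proposition \ref{even});

\vspace{0.1cm}
(iii) \ $\theta$ is an algebraic integer of norm $\pm2$ (Proposition \ref{two}).

\medskip

The guiding observation is that a frame can detect the $k$-th digit, for large $k$, only through frequencies with $\lambda\theta^{-k}$ close to $1/2$ modulo $1$. If $\theta$ is an algebraic integer, this condition ties together the neighbouring terms of the sequence $(\lambda\theta^{-j})_j$. For a quadratic unit it makes the sequence symmetric about $k$, and the symmetry is incompatible with \eqref{frame}. In case (i) only finitely many relations matter, and they involve only earlier digits. Averaging over the frequencies in question then produces a local operator $h_k$, and the existence of a frame reduces to a spectral gap for the sum of the $h_k$. We obtain the gap by an argument modelled on the East model of kinetically constrained spin systems \cite{CMRT}.

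Section 2 fixes the notation and describes the overlaps of the Cantor set with its translates. The negative results are proved in Section 3. In Section 4 we construct frames from weak limits of frame operators. The construction is applied to case (i) in Section 5, and to cases (ii) and (iii) in Section 6. Section 7 collects some remarks and open questions.

\section{\bf Preliminaries}

Throughout, $\theta>2$, $\mu=\mu_\theta$, $t_k=\theta^{-k}$ and $g=1-(\theta-1)^{-1}>0$. For $\omega\in\Omega=\{0,1\}^\N$ put
$$
X(\omega)=\sum_{k\ge1}\omega_kt_k,\qquad X_n(\omega)=\sum_{k=1}^n\omega_kt_k,\qquad K=X(\Omega).
$$
Then $\mu$ is the distribution of $X$ under the uniform product measure. The sets $X_n(\omega)+\theta^{-n}K$ are the {\it cylinders} of level $n$. Since $\theta^j-\theta^{j-1}-\dots-1\ge1$, the $2^n$ values of $\theta^nX_n$ are $1$-separated. Hence distinct cylinders of level $n$ are at distance at least $g\theta^{-n}$, and $X$ is injective. The largest gap of $K$ has length $g/\theta$.

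We identify $L^2(\mu)$ with $L^2(\Omega)$ and call the indices $k$ {\it sites}. Intervals of sites are intervals of integers. An operator {\it acts on} a set $J$ of sites if it is the tensor product of an operator in the coordinates $\omega_k$, $k\in J$, with the identity in the others. Let $E_k$ be the projection that averages over $\omega_k$, and let
$$
Q_k=I-E_k,\qquad E_J=\prod_{k\in J}E_k\quad(E_\emptyset=I),\qquad P_n=E_{(n,\infty)}.
$$
These projections commute. The range $V_n$ of $P_n$ consists of the functions of $\omega_1,\dots,\omega_n$. For fixed $s$, the projections $E_{(s,k)}Q_k$, $k>s$, are mutually orthogonal, and
\begin{equation}\label{first}
\sum_{k>s+\ell}E_{(s,k)}Q_k=E_{(s,s+\ell]}(I-P_{s+\ell}),\qquad \ell\ge0.
\end{equation}

The letter $\eta$ will denote a finitely supported sequence with entries in $\{0,\pm1\}$. Put $t(\eta)=\sum\eta_kt_k$, and define $\sigma^\eta f(\omega)=f(\omega-\eta)$ if $\omega-\eta\in\Omega$, and $\sigma^\eta f(\omega)=0$ otherwise. When $\eta$ is the $k$-th unit vector we write $\sigma_k$. Note that $Q_k=\frac12(I-\sigma_k-\sigma_k^*)$.

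Let $\mathfrak m$ be the Hausdorff measure of dimension $\log2/\log\theta$ on $\R$, normalized so that $\mathfrak m(K)=1$. Its restriction to $K$ is $\mu$ \cite{H}, so $L^2(\mu)$ is a subspace of $L^2(\mathfrak m)$. Let $\Pi$ be the projection onto this subspace, and let $U_tf(x)=f(x-t)$, a unitary operator on $L^2(\mathfrak m)$. The {\it local translation} $T_t$ is the restriction of $\Pi U_t$ to $L^2(\mu)$.

\begin{lem}\label{overlap}
Let $t\in\R$. For $\mu$-almost every $x\in K\cap(K+t)$, the digit sequences of $x$ and $x-t$ agree from some site on. Consequently
$$
T_t=\sum_{\eta:\ t(\eta)=t}\sigma^\eta .
$$
\end{lem}

\begin{proof}
Let $x=X(\omega)$ be a density point of $K\cap(K+t)$ along cylinders, and write $x-t=X(\omega')$. Suppose that $\omega_{n+1}\ne\omega'_{n+1}$ for infinitely many $n$. For such $n$, the map $y\mapsto\theta^n(y-X_n(\omega))$ takes the cylinder of level $n$ containing $x$ to $K$. It takes $K+t$ to $K+S_n$, where $S_n$ is $1$-separated and contains
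$$
s_n=\sum_{k\ge1}(\omega_{n+k}-\omega'_{n+k})t_k .
$$
We have $g/\theta\le|s_n|\le1$, $K\cap(K+s_n)\ne\emptyset$ and $\mu(K+S_n)\to1$. Passing to a subsequence, we obtain a $1$-separated set $S$ and a nonzero $s\in S$ with $K\subset K+S$ and $K\cap(K+s)\ne\emptyset$. The convex hulls of the sets $K+s'$, $s'\in S$, are at distance at least $g$ from one another, which exceeds every gap of $K$. Thus $K\subset K+s$, which is impossible.

The formula follows, since the sets $\{\omega:\omega-\eta\in\Omega\}$ with $t(\eta)=t$ are disjoint by the injectivity of $X$.
\end{proof}

Measures may be used in place of sums in \eqref{frame}, a point of view introduced in \cite{DHW}. We return to sums by the following theorem of Freeman and Speegle \cite{FS}.

\begin{theo}\label{discrete}
Let $\Psi$ be a bounded measurable map from $\R$ to a separable Hilbert space. Suppose that there is a positive $\sigma$-finite Borel measure $\nu$ for which $\int|\langle f,\Psi(\lambda)\rangle|^2d\nu(\lambda)$ lies between two positive multiples of $\|f\|^2$. Then $(\Psi(\lambda_j))_j$ is a frame for some sequence $(\lambda_j)_j$.
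\end{theo}

For $\Psi(\lambda)=e_\lambda$, the upper frame bound limits the number of repetitions of each $\lambda_j$, so they can be removed.

Finally, suppose that $\theta$ is algebraic, with primitive minimal polynomial $a_dx^d+\dots+a_0\in\Z[x]$. By Gauss's lemma, if a nonzero integer Laurent polynomial vanishes at $\theta$, then its highest coefficient is divisible by $a_d$ and its lowest by $a_0$. If $\theta$ is an algebraic integer whose conjugates all have the same modulus, then $\theta^d=|a_0|$. In particular, if a power of $\theta$ is an integer, then the minimal polynomial is $x^d-|a_0|$.

\section{\bf Non-existence of frames}

Suppose that \eqref{frame} holds, and let $\nu$ be the counting measure on $\Lambda$. For a finite set $S$ of sites put
$$
a_S(\lambda)=\prod_{k\in S}\sin(\pi\lambda t_k)\prod_{k\notin S}\cos(\pi\lambda t_k).
$$
The Walsh functions $W_S=\prod_{k\in S}(-1)^{\omega_k}$ are orthonormal, and
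$\langle W_S,e_\lambda\rangle=e^{-\pi i\lambda/(\theta-1)}\,i^{|S|}a_S(\lambda)$.
Hence, for distinct sets $S_1,\dots,S_J$ of the same cardinality,
\begin{equation}\label{walsh}
AJ\le\int(a_{S_1}+\dots+a_{S_J})^2\,d\nu\le BJ.
\end{equation}
For $0<\delta<1/2$ let $N_k(\delta)=\{\lambda:\dist(\lambda t_k,\frac12+\Z)<\delta\}$. The next lemma and proposition are a version of the argument of \cite{PLT,FSW}.

\begin{lem}\label{conc}
Fix $\delta$ and a cardinality $|S|\ge1$. The integral of $a_S^2\,d\nu$ over the complement of $\bigcup_{k\in S}N_k(\delta)$ tends to $0$ as $\min S\to\infty$.
\end{lem}

\begin{proof}
On this complement,
$|a_S(\lambda)|\le(\sin\pi\delta)^{-|S|}\,|a_\emptyset(\lambda)|\min\{1,\pi|\lambda|t_{\min S}\}$.
Since $\int a_\emptyset^2\,d\nu\le B$, dominated convergence applies.
\end{proof}

\begin{prop}\label{odd}
If $\theta^m=b$ is an odd integer, then $\mu_\theta$ is not F-spectral.
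\end{prop}

\begin{proof}
Let $b\delta<1/2$ and $k>m$. Then $N_k(\delta)\subset N_{k-m}(b\delta)$, so on $N_k(\delta)$ we have $|a_{\{k\}}|\le\tan(\pi b\delta)\,|a_{\{k-m,k\}}|$. Letting $k\to\infty$, we get $A\le B\tan^2(\pi b\delta)$ from \eqref{walsh} and Lemma \ref{conc}. This fails for small $\delta$.
\end{proof}

For a quadratic unit, one vanishing factor of $a_\emptyset$ does not force another. We use pairs of sites instead, and compare many pairs at once.

\begin{proof}[Proof of Theorem \ref{quad}]
Some power $\beta$ of $\theta$ is a quadratic unit of norm $1$. If $\beta+\beta^{-1}=u$, then $\beta^3+\beta^{-3}=u^3-3u$ is even. Let $\theta^m=\beta^3$. By the recurrence for traces,
$$
L_D:=\theta^D+\theta^{-D}\in2\Z\qquad\hbox{for all }D\in m\Z .
$$
Fix an integer $J>(6B/A)^2$ and put $n=4J+1$. Choose $\delta$ so that $4\pi BL_{nm}\delta<A/6$.

Consider the sites $k+m,k+2m,\dots,k+nm$, where $k>nm$ is large. By Lemma \ref{conc}, each pair of these sites can be labelled $c,c'$ in such a way that
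\begin{equation}\label{pair}
\int_{N_c(\delta)}a_{\{c,c'\}}^2\,d\nu\ge A/3 .
\end{equation}
There are $2Jn$ pairs, so some site $c$ satisfies \eqref{pair} with at least $2J$ sites $c'$. At least $J$ of these lie on the same side of $c$. Write $J$ of them as $c+D$, $D\in\mathcal J$. The triples $S_D=\{c-D,c,c+D\}$, $D\in\mathcal J$, are then distinct.

Put $x_\pm=\pi\lambda t_{c\pm D}$, and let $r_D(\lambda)$ be the product defining $a_{\{c\}}$ with the factors at $c\pm D$ omitted. Then
\begin{align*}
a_{\{c,c+D\}}^2+a_{\{c\}}a_{S_D}
&=r_D^2\big(\sin^2x_+\cos^2x_-+\cos x_+\cos x_-\sin x_+\sin x_-\big)\\
&=r_D^2\,\sin x_+\cos x_-\sin(\pi L_D\lambda t_c).
\end{align*}
Since $L_D$ is even, the last factor has modulus at most $\pi L_{nm}\delta$ on $N_c(\delta)$. Moreover, $r_D^2$ is the sum of $a_S^2$ over the four sets $S$ with $\{c\}\subset S\subset S_D$, so $\int r_D^2\,d\nu\le4B$. Sum over $D$ and integrate over $N_c(\delta)$. By the Cauchy--Schwarz inequality and \eqref{walsh},
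$$
\frac{AJ}3\le\int|a_{\{c\}}|\,\Big|\sum_{D\in\mathcal J}a_{S_D}\Big|\,d\nu+4\pi BL_{nm}\delta J\le B\sqrt J+\frac{AJ}6 .
$$
This contradicts the choice of $J$.
\end{proof}

\section{\bf Frames from limit operators}

Let $\CC$ be the convex cone of operators
$$
f\mapsto\int\langle f,e_\lambda\rangle e_\lambda\,d\nu(\lambda),
$$
where $\nu$ is a finite positive measure on $\R$. These operators are positive and compact. Let $\LL$ be the weak$^*$ closure of $\CC$ in the bounded operators on $L^2(\mu)$, regarded as the dual of the trace class. It is a convex cone of positive operators, and it contains the limit of each of its bounded sequences that converges in the weak operator topology.

Our first lemma supplies elements of $\LL$. It is a weighted form of the Fourier asymptotics of fractal measures studied by Strichartz \cite{S90}. Positive definiteness refers to $\R$ as a discrete group. Recall that a character of a subgroup, extended by zero, is positive definite.

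\begin{lem}\label{member}
Let $\gamma$ be positive definite on $\R$, and suppose that $\gamma(t)T_t\ne0$ for only finitely many $t$. Then $\sum_t\gamma(t)T_t\in\LL$.
\end{lem}

\begin{proof}
We may multiply $\gamma$ by the positive definite function $|\Phi\cap(\Phi+t)|/|\Phi|$, where $\Phi$ is a finite set. By taking $\Phi$ to be a large generalized arithmetic progression, we make this factor as close to $1$ as we wish on any given finite set. So we can assume that $\gamma$ has finite support. Then $w(\lambda)=\sum\gamma(t)e(-\lambda t)\ge0$.

Let $\kappa(u)=\max\{0,1-|u|/g\}$ and $c^{-1}=\iint\kappa(x-y)\,d\mu(x)\,d\mu(y)$. Let $A_n^t$ be the integral operator on $L^2(\mu)$ with kernel $c\,2^n\kappa(\theta^n(x-y-t))$. There is a finite positive measure $\nu_n$ with $c\,2^n\kappa(\theta^nu)=\int e(\lambda u)\,d\nu_n(\lambda)$. The operator $\sum\gamma(t)A_n^t$ is the element of $\CC$ given by $w\,d\nu_n$. It remains to prove that $(A_n^t)_n$ is bounded and converges weakly to $T_t$.

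An interval of length $2g\theta^{-n}$ meets at most three cylinders of level $n$. Hence $A_n^t$ has norm at most $3c$ on $L^\infty(\mu)$ and, by Schur's test, on $L^2(\mu)$. Let $f\in V_N$ and $x=X(\omega)$. If $x\notin K+t$, then $A_n^tf(x)=0$ for large $n$. If $x\in K+t$, only the cylinder of level $n$ containing $x-t$ contributes. By Lemma \ref{overlap}, for almost every such $x$ and all large $n$,
$$
A_n^tf(x)=f(x-t)\,b_n(\omega),\qquad b_n(\omega)=c\int\kappa\Big(\sum_{k\ge1}\omega_{n+k}t_k-y\Big)\,d\mu(y).
$$
The functions $b_n$ are uniformly bounded, have mean $1$ and are independent of $\omega_1,\dots,\omega_n$. So $b_n\to1$ weak$^*$ in $L^\infty$, and $A_n^tf\to T_tf$ weakly. The union of the $V_N$ is dense, which finishes the proof.
\end{proof}

\begin{lem}\label{HB}
Let $L\in\LL$, $H\in\N$ and $\varepsilon>0$. Some finite convex combination of the operators $P_hLP_h$, $h\ge H$, is within $\varepsilon$ of $\CC$ in the operator norm.
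\end{lem}

\begin{proof}
Otherwise we apply the Hahn--Banach theorem in the space of self-adjoint compact operators. It gives a self-adjoint trace class operator $T$ and $\delta>0$ such that $\tr(TA)\ge\delta+\tr(TP_hLP_h)$ for all $A\in\CC$ and $h\ge H$. Letting $h\to\infty$, we get $\tr(TA)\ge\delta+\tr(TL)$ on $\CC$. This contradicts $L\in\LL$.
\end{proof}

The following criterion says that it is enough to detect the high levels while almost ignoring any prescribed low levels.

\begin{prop}\label{crit}
Suppose that there is a constant $C$ with the following property. For every large $n$ and every $\varepsilon>0$ there are $n'>n$ and $L\in\LL$ such that
\begin{equation}\label{cut}
\|L\|\le C,\qquad\|P_nLP_n\|\le\varepsilon,\qquad L\ge I-P_{n'}-\tfrac14I .
\end{equation}
Then $\mu$ is F-spectral.
\end{prop}

\begin{proof}
Let $\varepsilon_j=2^{-j}/100$. We choose $n_j<n_j'\le n_{j+1}$ and $L_j$ so that \eqref{cut} holds for $(n_j,\varepsilon_j,n_j',L_j)$. Start with a large $n_1$ and with $n_2=n_1'$. Once $L_j$ and $L_{j+1}$ are chosen, Lemma \ref{HB} gives $A_j\in\CC$ within $\varepsilon_j$ of a convex combination of operators $P_hL_jP_h$ with $h\ge n_{j+1}'$. Let $n_{j+2}$ be the largest $h$ that occurs, and continue.

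Fix $f$, take $n_{j+1}'\le h\le n_{j+2}$, and put $u=(P_h-P_{n_j})f$. Since $L_j\ge0$,
$$
\tfrac12\langle L_ju,u\rangle-\varepsilon_j\|f\|^2\le\langle L_jP_hf,P_hf\rangle\le2\langle L_ju,u\rangle+2\varepsilon_j\|f\|^2 .
$$
By \eqref{cut},
\begin{align*}
\langle L_ju,u\rangle&\le C\|(P_{n_{j+2}}-P_{n_j})f\|^2,\\
\langle L_ju,u\rangle&\ge\tfrac34\|(P_{n_{j+1}'}-P_{n_j'})f\|^2-\tfrac14\|(P_{n_j'}-P_{n_j})f\|^2 .
\end{align*}
The intervals $(n_j,n_j']$ are disjoint, and the intervals $(n_j,n_{j+2}]$ overlap at most twice. Summing over $j$ gives
$$
\tfrac38(I-P_{n_1'})-\big(\tfrac18+\tfrac1{50}\big)I\le\sum_jA_j\le(4C+1)I .
$$
The exponentials are complete in $L^2(\mu)$ and $V_{n_1'}$ is finite dimensional. Approximating a basis of $V_{n_1'}$ by finite sums of exponentials, we find $A_0\in\CC$ with $A_0\ge P_{n_1'}-\frac18I$. Then $\frac38A_0+\sum_{j\ge1}A_j$ is bounded and is at least $\frac16I$. Now apply Theorem \ref{discrete} to the sum of the corresponding measures.
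\end{proof}

We next weaken the hypothesis. The operator $E_{(s,s+\ell]}(I-P_{s+\ell})$ projects onto the span of those $W_S$ for which $S$ misses $(s,s+\ell]$ but contains a later site. It will be enough to detect these. The sets $S$ with few long gaps have positive density, and they are detected by a law of large numbers.

\begin{lem}\label{lln}
Suppose that $T_{t_k}=\sigma_k$ for all $k$. Let $n$ be large, let $n'>n$, and put
$$
D=\frac1{n'-n}\sum_{n<k\le n'}Q_k .
$$
There is $G\in\LL$ with $D^2\le G\le\frac94I$ such that $\|P_nGP_n\|\to0$ as $n'\to\infty$.
\end{lem}

\begin{proof}
On $L^2(\mathfrak m)$ let $y_k=\frac12(I-U_{t_k}-U_{-t_k})$, and let $Y$ be the average of the $y_k$ over $n<k\le n'$. Let $G$ be the restriction of $\Pi Y^2$ to $L^2(\mu)$. Its coefficients form the convolution square of a real even function, so $G\in\LL$ by Lemma \ref{member}. For $f\in L^2(\mu)$ we have $\Pi y_kf=Q_kf$. Hence
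$$
\|Df\|^2\le\|Yf\|^2=\langle Gf,f\rangle\le\tfrac94\|f\|^2 .
$$

Now let $f\in V_n$ and $\|f\|=1$. Then $|f|\le2^{n/2}$, and $y_kf$ vanishes on $K$ for $k>n$. It follows that for $n<k<k'$,
$$
|\langle y_kf,y_{k'}f\rangle|\le2^n\sum_\pm\mu\{x:0<\dist(x\pm t_k,K)\le t_{k'}\}.
$$
Choose $k_0$ with $g\theta^{k_0}>2$, and let $n\ge k_0$. A point of $K$ within $t_{k'}$ of $x\pm t_k$ lies in the same cylinder of level $k-k_0$ as $x$. By self-similarity, the right side therefore depends only on $n$ and $k'-k$. It tends to $0$ as $k'-k\to\infty$, since the sets decrease to the empty set. Thus $\|Yf\|\to0$ uniformly in $f$ as $n'\to\infty$.
\end{proof}

\begin{prop}\label{gap}
Suppose that $T_{t_k}=\sigma_k$ for all $k$. Suppose also that there are $\ell$ and $C$ such that for every large $s$, some $F_s\in\LL$ satisfies
\begin{equation}\label{gapeq}
\|F_s\|\le C,\qquad F_sP_s=0,\qquad F_s\ge E_{(s,s+\ell]}(I-P_{s+\ell})-\tfrac18I .
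\end{equation}
Then $\mu$ is F-spectral.
\end{prop}

\begin{proof}
Let $n$ be large, $M\ge\ell$ and $n'=n+M+\ell$. Let $F$ be the average of the $F_s$ over $n<s\le n+M$. For these $s$,
$$
E_{(s,s+\ell]}(I-P_{s+\ell})\ge I-P_{n'}-\sum_{s<k\le s+\ell}Q_k .
$$
With $D$ and $G$ as in Lemma \ref{lln}, we get $F\ge I-P_{n'}-2\ell D-\frac18I$. Since $2\ell D\le\frac18I+8\ell^2D^2$, the operator $L=F+8\ell^2G$ satisfies \eqref{cut} for large $M$, with the constant $C+18\ell^2$.
\end{proof}

\section{\bf Frames for non-resonant contraction}

In this section, until the proof of Theorem \ref{nonres} is complete, we assume that $\theta$ is not resonant and that no power of $\theta$ is an integer. Taking $p=0$ in \eqref{res}, we see that the map $\eta\mapsto t(\eta)$ is injective. In particular, $T_{t_k}=\sigma_k$.

Relations involving only positive powers of $\theta$ are still possible. Let $\RR$ be the set of nonzero $p\in x\Z[x]$ with coefficients in $\{0,\pm1\}$ and with $p(\theta)\in\Z$.

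\begin{lem}\label{finite}
The set $\RR$ is finite. If it is not empty, then $\theta$ is an algebraic integer with two conjugates of different modulus.
\end{lem}

\begin{proof}
If $\RR\ne\emptyset$, then $\theta$ is an algebraic integer. Let $\theta_1$ be a conjugate of largest modulus. As no power of $\theta$ is an integer, there is a conjugate $\theta_2$ with $|\theta_2|<|\theta_1|$. For $p\in\RR$ of degree $J$,
$$
g|\theta_1|^J\le|p(\theta_1)|=|p(\theta_2)|\le J\max\{1,|\theta_2|\}^J ,
$$
so $J$ is bounded.
\end{proof}

Let $R$ be the largest degree in $\RR$, with $R=0$ if $\RR$ is empty. For $k>R$ define
$$
h_k=\frac12\sum_{m\in\Z}(-1)^mT_{mt_k}.
$$
This is the limit operator attached to the condition $\lambda t_k\in\frac12+\Z$. If $t(\eta)=mt_k$, then $\eta$ vanishes after the site $k$ by non-resonance, and $\sum_{i\ge1}\eta_{k-i}x^i\in\RR\cup\{0\}$. Therefore the sum is finite, and
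\begin{equation}\label{hk}
h_k=\Big(I+\sum_{p\in\RR}(-1)^{p(\theta)}\sigma^{\eta(p,k)}\Big)Q_k ,
\end{equation}
where $\eta(p,k)$ carries the coefficient of $x^i$ in $p$ at the site $k-i$. The $h_k$ are shifts of a single operator, and $h_k$ acts on the sites $[k-R,k]$. They are positive by Lemma \ref{member}, and $h_kE_k=E_kh_k=0$. Put $\delta=3^{-R-1}$, so that $0\le\delta h_k\le I$.

The sum of the $h_k$ is unbounded. The next lemma provides a bounded substitute by means of a Riesz product.

\begin{lem}\label{riesz}
Let $\ell>R$, and let $J$ be a set of sites larger than $R$ that are congruent modulo $\ell$. Then $I-\prod_{j\in J}(I-\delta h_j)\in\LL$.
\end{lem}

\begin{proof}
The factors commute and the partial products decrease, so we may assume that $J$ is finite. By telescoping, it suffices to show that $h_jZ\in\LL$, where $j\in J$ and $Z=\prod_{i\in J,\,i>j}(I-\delta h_i)$.

Expand $h_i$ by \eqref{hk} as a combination of the $\sigma^\eta$. The coefficients are real, are unchanged under $\eta\mapsto-\eta$, and have total modulus at most $3^{R+1}$. So replacing each $\sigma^\eta$ in $I-\delta h_i$ by the unit mass at $t(\eta)$ yields a positive definite function. The factors of $Z$ act on disjoint sets of sites larger than $j$. Hence $Z=\sum b_\eta\sigma^\eta$, with $\eta$ supported after $j$, and the function $\gamma_1$ with masses $b_\eta$ at $t(\eta)$ is the convolution of these positive definite functions.

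Let $\gamma_0(mt_j)=\frac12(-1)^m$, and let $\gamma_0=0$ off $\Z t_j$. Then $\gamma=\gamma_0*\gamma_1$ is positive definite. If $\eta$ is supported after $j$ and $t(\eta')=t(\eta)+mt_j$, then non-resonance forces $\eta'=\eta$ after $j$. By Lemma \ref{overlap}, $T_{t(\eta)+mt_j}=T_{mt_j}\sigma^\eta$. Thus $\sum\gamma(t)T_t=h_jZ$, with finitely many nonzero terms, and Lemma \ref{member} applies.
\end{proof}

If $\RR\ne\emptyset$, the equation $h_kf=0$ does not imply that $f$ is independent of $\omega_k$. We show that these equations together do imply it, on a suitable cylinder.

\begin{lem}\label{seed}
There are $b>R$ and a word ${\bf w}\in\{0,1\}^b$ with the following property. If $N\ge b$, $f\in V_N$ and $h_kf=0$ for $R<k\le N$, then $f$ is constant on the cylinder $\{\omega:\omega_1\cdots\omega_b={\bf w}\}$.
\end{lem}

\begin{proof}
If $\RR=\emptyset$, then $h_k=Q_k$ and any word will do. So let $\RR\ne\emptyset$. We consider the finite dimensional real space of $\Q$-linear maps $\xi:\Q(\theta)\to\R$. No power of $\theta$ is rational, so the hyperplanes $\xi(t_k)=0$ are distinct.

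Suppose that $k>R$, that $\xi(t_k)=0$, and that $\xi(t_j)\ne0$ for all $j<k$. Let $\omega$ follow the signs of $\xi$ before $k$, which means that for $j<k$ we have $\omega_j=1$ exactly when $\xi(t_j)>0$. Then $\omega_1\cdots\omega_{k-1}$ is the unique maximizer of $\sum_{j<k}\omega_j\xi(t_j)$. For $p\in\RR$ we have $\xi(t(\eta(p,k)))=p(\theta)\xi(t_k)=0$, and hence $\omega-\eta(p,k)\notin\Omega$. By \eqref{hk},
\begin{equation}\label{free}
h_kf(\omega)=Q_kf(\omega)\qquad\hbox{for all such }\omega .
\end{equation}

Let $\tau_1,\tau_2$ be embeddings of $\Q(\theta)$ in ${\mathbb C}$ such that $\theta_i=\tau_i(\theta)$ satisfy $|\theta_2|<|\theta_1|$. Choose $z\in{\mathbb C}$ so that $\xi_0=\re(z\tau_1)$ does not vanish at $t_1,\dots,t_R$. Let $O$ be the open convex set of those $\xi$ that have the same strict signs as $\xi_0$ at $t_1,\dots,t_R$. Call a site $k$ {\it cut} if $\xi(t_k)=0$ for some $\xi\in O$. The maps
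$$
\xi_0-\re\big(z(\theta_2/\theta_1)^k\tau_2\big)
$$
vanish at $t_k$ and converge to $\xi_0$. So there is $b>R$ such that all sites after $b$ are cut. At an uncut site $j$, the sign of $\xi(t_j)$ is constant on $O$. Let $\Omega'$ be the set of those $\omega$ that follow these signs at all uncut sites.

We claim that the restriction of $f$ to $\Omega'$ is independent of $\omega_k$ for every cut $k\le N$. Assume this for the earlier cut sites, and note that $k>R$. Choose $\xi\in O$ with $\xi(t_k)=0$ and $\xi(t_j)\ne0$ for $j<k$. Given $\omega\in\Omega'$, we can reset its cut coordinates before $k$ so that it follows the signs of $\xi$ before $k$. This does not change $f$, for either value of $\omega_k$. Now \eqref{free} shows that the two values of $f$ agree, which proves the claim. Take ${\bf w}$ to be the first $b$ digits of any element of $\Omega'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonres}]
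We verify the hypothesis of Proposition \ref{gap}. Choose an integer $r\ge1$ so that $\ell=rb+1$ satisfies $2\ell(1-2^{-b})^r\le1/8$. For $k>\ell$, divide the sites $(k-\ell,k)$ into $r$ blocks of length $b$. Let $B_k$ be the operator of multiplication by the indicator of the event that $\omega$ spells ${\bf w}$ on at least one block. Then
\begin{equation}\label{rare}
\|E_{(k-\ell,k)}(I-B_k)\|^2=(1-2^{-b})^r .
\end{equation}

Let $f$ be a function of the sites $(k-\ell,k]$ with $h_jf=0$ for $k-\ell+R<j\le k$. Fix the coordinates before any one block, and apply Lemma \ref{seed} from that block on. This shows that $B_kQ_kf=0$. The $h_j$ are positive and the space is finite dimensional, so
\begin{equation}\label{local}
B_kQ_k\le C_1\sum_{k-\ell+R<j\le k}h_j .
\end{equation}
By shift invariance, $C_1$ is independent of $k$. Tensoring with the identity shows that \eqref{local} holds on $L^2(\mu)$.

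Fix $s$ and $f\in L^2(\mu)$. For $k>s+\ell$ put $f_k=E_{(s,k-\ell]}f$. Then
$$
E_{(s,k)}Q_kf=E_{(k-\ell,k)}B_kQ_kf_k+E_{(k-\ell,k)}(I-B_k)Q_kf_k .
$$
By \eqref{rare} and \eqref{local},
$$
\|E_{(s,k)}Q_kf\|^2\le2C_1\sum_{k-\ell+R<j\le k}\langle h_jf_k,f_k\rangle+\frac1{8\ell}\|Q_kf_k\|^2 .
$$
We have $E_{(s,k-\ell]}Q_k\le\sum_{k-\ell<i\le k}E_{(s,i)}Q_i$, so $\sum_k\|Q_kf_k\|^2\le\ell\|f\|^2$. For $j$ in the range above, $h_j$ commutes with $E_{(s,k-\ell]}$ and $E_{(s,j-\ell]}$, and the first of these projections is dominated by the second. Summing over $k$ and using \eqref{first}, we obtain
\begin{equation}\label{east}
E_{(s,s+\ell]}(I-P_{s+\ell})\le2C_1\ell\sum_{j>s+R}h_jE_{(s,j-\ell]}+\tfrac18I .
\end{equation}

Split the sites $j>s+R$ into the residue classes $J_1,\dots,J_\ell$ modulo $\ell$. If $i<j$ lie in the same class, then $h_iE_{(s,j-\ell]}=0$. Hence $E_{(s,j-\ell]}\le\prod_{i\in J_a,\,i<j}(I-\delta h_i)$ for $j\in J_a$, and both sides commute with $h_j$. By telescoping,
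$$
\sum_{j\in J_a}h_jE_{(s,j-\ell]}\le\frac1\delta\Big(I-\prod_{j\in J_a}(I-\delta h_j)\Big).
$$
Now put
$$
F_s=\frac{2C_1\ell}\delta\sum_{a=1}^\ell\Big(I-\prod_{j\in J_a}(I-\delta h_j)\Big).
$$
Then $F_s\in\LL$ by Lemma \ref{riesz}, $\|F_s\|\le2C_1\ell^2/\delta$, and $F_sP_s=0$. Together with \eqref{east}, this gives \eqref{gapeq}.
\end{proof}

It remains to recognize non-resonant numbers.

\begin{lem}\label{check}
Let $\theta>2$. If $\theta$ is not an algebraic integer, or is an algebraic integer with $|a_0|\ge3$, then $\theta$ is not resonant.
\end{lem}

\begin{proof}
Suppose that $p(\theta)+q(\theta^{-1})=m$ as in \eqref{res}. Then $\theta$ is algebraic. The lowest coefficient of this relation is $\pm1$ or $\pm2$, so $|a_0|\le2$. This settles the second case. In the first case $|a_d|\ge2$, so the highest coefficient is not $\pm1$, and thus $p=0$. Now $|m|\le2/(\theta-1)<2$, and for the same reason $m=0$. The highest coefficient must then be $\pm2$. This is impossible, because $\sum_{i\ge1}2\theta^{-i}<2$.
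\end{proof}

\begin{coro}\label{units}
Let $\theta>2$ be algebraic. Then $\mu_\theta$ is F-spectral in each of the following cases:

\vspace{0.1cm}
\ {\rm (i)} one of $\theta$, $1/\theta$ has conjugates $x,y$ with $3\le|y|\le|x|-4$;

\vspace{0.1cm}
{\rm (ii)} $\theta\ge4$, and $\theta$ has a conjugate on the unit circle.

\vspace{0.1cm}
\noindent In particular, this holds for all Salem numbers $\theta\ge4$, and for infinitely many Pisot units of each degree $d\ge3$.
\end{coro}

\begin{proof}
In both cases $\theta$ has conjugates of different modulus, so no power of $\theta$ is an integer. Suppose that $p(\theta)+q(\theta^{-1})=m$ as in \eqref{res}. The same relation holds at each conjugate.

(i) Let $v\in x\Z[x]$ have coefficients of modulus at most $2$. Then $|v(1/x)|<1$ and $|v(1/y)|<1$. If $v\ne0$, then $|v(x)-v(y)|\ge4$. This is clear in degree $1$, and in degree $J\ge2$ it follows from
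$$
|x|^J-|y|^J-2\sum_{j=1}^{J-1}(|x|^j+|y|^j)\ge|x|^{J-1}+|y|^{J-1}.
$$
If $x,y$ are conjugates of $1/\theta$, subtracting the two relations gives $q=0$. If they are conjugates of $\theta$, it gives $p=0$. Then $m=q(1/x)=0$, and $q=0$ because $|x|>3$. Either way we have a contradiction.

(ii) Here $1/\theta$ is a conjugate of $\theta$. Let $J\ge1$ be the larger of the degrees of $p$ and $q$. The conjugate on the unit circle gives $|m|\le3J$. One of $\theta$, $1/\theta$ gives
$$
|m|\ge\theta^J-2\sum_{j=1}^{J-1}\theta^j-\frac2{\theta-1}\ge\frac{4^J+6}3>3J ,
$$
again a contradiction.

Finally, for large integers $a$, the polynomial $\prod_{j=0}^{d-1}(x-ja)-1$ has a real root $\alpha$ near $0$, and its other roots are near $a,2a,\dots,(d-1)a$. It is irreducible, since every monic integer factor of positive degree has constant term $\pm1$ and so must vanish at $\alpha$. The Pisot unit $1/|\alpha|$ satisfies (i).
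\end{proof}

\section{\bf Frames for even norm}

In the two remaining cases $\theta$ is an algebraic integer with $a_0$ even. For a character $\chi$ of the additive group $\theta^{-k}\Z[\theta]$, let $\Pi_{k,\chi}$ be the operator that acts on the sites $[1,k]$ as the orthogonal projection onto the function $\chi(X_k)$.

\begin{lem}\label{char}
If $\theta$ is an algebraic integer and not a unit, then $\Pi_{k,\chi}\in\LL$.
\end{lem}

\begin{proof}
If $t(\eta)\in\theta^{-k}\Z[\theta]$, then $\eta$ vanishes after $k$, for otherwise $1\in\theta\Z[\theta]$. Therefore
$$
\sum_{t\in\theta^{-k}\Z[\theta]}\chi(t)T_t=\prod_{j=1}^k\big(I+\chi(t_j)\sigma_j+\overline{\chi(t_j)}\sigma_j^*\big)=2^k\Pi_{k,\chi},
$$
and Lemma \ref{member} applies.
\end{proof}

\begin{prop}\label{even}
If a power of $\theta$ is an even integer, then $\mu_\theta$ is F-spectral.
\end{prop}

\begin{proof}
The minimal polynomial of $\theta$ is $x^d-b$, with $b\ge4$ even. Grouping the sites modulo $d$, we write $X=\sum_{i=1}^d\theta^{d-i}X^{[i]}$, where the $X^{[i]}$ are independent and have distribution $\mu_b$. By \cite{JP}, $\mu_b$ has an orthonormal basis $\{e_\lambda\}_{\lambda\in\Lambda}$. So the functions $\phi=e(\sum_i\lambda_iX^{[i]})$, $(\lambda_i)\in\Lambda^d$, form an orthonormal basis of $L^2(\mu)$.

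Given $\phi$, define a character of $\Q(\theta)$ by $\chi(\sum_i\theta^{d-i}q_i)=e(\sum_i\lambda_iq_i)$, $q_i\in\Q$. Then $\chi(X_k)\to\phi$ uniformly, and $\Pi_{k,\chi}$ converges strongly to the projection onto $\phi$. This projection therefore lies in $\LL$. Let $L\in\LL$ be the projection onto the closed span of all but finitely many of the $\phi$. If enough of them are omitted, then $\|P_nLP_n\|\le\varepsilon$. As $I-L$ has finite rank, $I-L\le P_{n'}+\frac14I$ for large $n'$. Thus Proposition \ref{crit} applies.
\end{proof}

\begin{prop}\label{two}
If $\theta>2$ is an algebraic integer with $|a_0|=2$, then $\mu_\theta$ is F-spectral.
\end{prop}

\begin{proof}
We use Proposition \ref{gap}. Suppose that $t(\eta)=t_k$, and that $\eta$ is not the $k$-th unit vector. The resulting relation has an even lowest coefficient, so $\eta_k=-1$ and $\eta$ vanishes after $k$. Thus $2=p(\theta)$, where $p\in x\Z[x]$ is nonzero with coefficients in $\{0,\pm1\}$. But $|p(\theta)|\ge\theta>2$. Hence $T_{t_k}=\sigma_k$.

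Since $|a_0|<\theta$, there is an embedding $\tau$ of $\Q(\theta)$ with $|\tau(\theta)|<1$. Put
$$
\xi_k(t)=t-t_k\re\tau(t/t_k),\qquad X^{(k)}=\sum_{j<k}\omega_j\xi_k(t_j).
$$
Then $\xi_k(t_k)=0$ and $|X^{(k)}-X|\le C_0t_k$, where $C_0=2+(1-|\tau(\theta)|)^{-1}$. Fix $\ell$ with $C_0\theta^{-\ell}\le g/4$. For $k>s+\ell$, let $G_k$ act on the sites $[1,k)$ by the kernel
\begin{equation}\label{kernel}
2^s\exp\big(-\theta^s|X^{(k)}(\omega)-X^{(k)}(\omega')|\big)
\end{equation}
with respect to the uniform probability measure. In what follows, $c$ and $C$ denote positive constants that depend only on $\theta$.

First, $G_kQ_k\in\LL$. As $\Z[\theta]/\theta\Z[\theta]$ has order $2$, there is a character $\chi_k$ of $\theta^{-k}\Z[\theta]$ with $\chi_k(t_k)=-1$ and $\chi_k(t_j)=1$ for $j<k$. For $\chi(t)=\chi_k(t)e(\lambda\xi_k(t))$, the operator $\Pi_{k,\chi}$ is the product of $Q_k$ and the projection onto $e(\lambda X^{(k)})$ on the sites $[1,k)$. Since $2^se^{-\theta^s|u|}$ is the Fourier transform of a finite positive measure, integration in $\lambda$ and Lemma \ref{char} give the assertion.

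Second, $G_k\ge cE_{(s,k)}$. On the distinct cylinders of level $s$, the function $\theta^sX^{(k)}$ takes values in intervals of length at most $2$ that are at distance at least $g/2$ from one another. So for $u\in V_s$ there is a piecewise linear, compactly supported $\varphi$ with
$$
\varphi(\theta^sX^{(k)})=u,\qquad\int(|\varphi|^2+|\varphi'|^2)\le C2^s\|u\|^2 .
$$
Let $f\in V_{k-1}$, and let $\nu_f$ be the image of the measure $f\,d\mu$ under $\theta^sX^{(k)}$. The Fourier transform of $e^{-|x|}$ is $2/(1+4\pi^2\lambda^2)$. By Plancherel's theorem and the Cauchy--Schwarz inequality,
\begin{align*}
|\langle f,u\rangle|^2=\Big|\int\overline\varphi\,d\nu_f\Big|^2
&\le\frac12\int(|\varphi|^2+|\varphi'|^2)\iint e^{-|x-y|}\,d\nu_f(x)\,d\overline{\nu_f}(y)\\
&\le C\|u\|^2\langle G_kf,f\rangle .
\end{align*}
Taking $u=E_{(s,k)}f$ proves the assertion.

Third, $\sum_{k>s+\ell}G_kQ_k$ has norm at most $C$. For $j\ge s$, let $G^{(j)}$ act on the sites $[1,j]$ by the kernel \eqref{kernel} with $X_j$ in place of $X^{(k)}$. Put $\Delta_s=G^{(s)}$, and $\Delta_j=G^{(j)}-G^{(j-1)}E_j$ for $j>s$. The values of $\theta^sX_s$ are $1$-separated, and $|(e^{-x})'|=e^{-x}$. So Schur's test gives
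$$
\|\Delta_j\|\le C\theta^{s-j},\qquad\|G_k-G^{(k-1)}\|\le C\theta^{s-k}.
$$
Since $G^{(k-1)}=\sum_{s\le j<k}\Delta_jE_{(j,k)}$, we can write
$$
\sum_{k>s+\ell}G_kQ_k=\sum_{k>s+\ell}(G_k-G^{(k-1)})Q_k+\sum_{j\ge s}\Delta_j\sum_{k>\max\{j,s+\ell\}}E_{(j,k)}Q_k .
$$
The innermost sum is a projection, and the bound follows.

By \eqref{first}, the operator $F_s=c^{-1}\sum_{k>s+\ell}G_kQ_k$ satisfies \eqref{gapeq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The necessity is Proposition \ref{odd}. Conversely, suppose that $\theta$ is not a unit and that no power of $\theta$ is an odd integer. If a power is an even integer, use Proposition \ref{even}. If $\theta$ is an algebraic integer with $|a_0|=2$, use Proposition \ref{two}. In all other cases, Lemma \ref{check} and Theorem \ref{nonres} apply.
\end{proof}

\section{\bf Remarks}

The set $\RR$ can be nonempty, as the example $\theta^2-\theta=3$ shows. There $h_k$ has a larger kernel than $Q_k$, and Lemma \ref{seed} is needed. Its induction works because $h_k$ involves no site after $k$.

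Resonance alone does not prevent a frame: the real root of $x^3-2x^2-2$ is resonant, and it admits a frame by Proposition \ref{two}. The ratios that remain undecided for $\theta>2$ are all resonant units of degree at least three. A simple example is the largest root of $x^3-7x+1$, for which $\theta^2+\theta^{-1}=7$. The proof of Theorem \ref{quad} used infinitely many two-sided relations, all symmetric about one site. This suggests the following question.

{\it Is $\mu_\theta$ F-spectral for every unit $\theta>2$ none of whose powers is quadratic?}

By \cite{D}, none of the frames obtained here can be an orthonormal basis unless $\theta$ is an even integer. Our construction passes through the Hahn--Banach theorem and Theorem \ref{discrete}. It does not give explicit frequencies, and it does not address the existence of Riesz bases, which was also raised in \cite{DHL}. For $N\ge3$ consecutive digits, relations with larger coefficients enter the argument of Section 5, and we have not attempted that classification.

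\begin{thebibliography}{99}

\bibitem{CMRT}
{\sc N. Cancrini, F. Martinelli, C. Roberto and C. Toninelli}, {\it Kinetically constrained spin models}, Probab. Theory Related Fields 140 (2008), 459--504.

\bibitem{D}
{\sc X.-R. Dai}, {\it When does a Bernoulli convolution admit a spectrum?}, Adv. Math. 231 (2012), 1681--1693.

\bibitem{DHL}
{\sc X.-R. Dai, X.-G. He and K.-S. Lau}, {\it On spectral $N$-Bernoulli measures}, Adv. Math. 259 (2014), 511--531.

\bibitem{PLT}
{\sc J. de Dios Pont, L. Liehr and M. A. Taylor}, {\it Cantor measures with odd base do not admit Fourier frames}, arXiv:2607.08656.

\bibitem{DHW}
{\sc D. Dutkay, D. Han and E. Weber}, {\it Continuous and discrete Fourier frames for fractal measures}, Trans. Amer. Math. Soc. 366 (2014), 1213--1235.

\bibitem{DL}
{\sc D. Dutkay and C.-K. Lai}, {\it Uniformity of measures with Fourier frames}, Adv. Math. 252 (2014), 684--707.

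\bibitem{FS}
{\sc D. Freeman and D. Speegle}, {\it The discretization problem for continuous frames}, Adv. Math. 345 (2019), 784--813.

\bibitem{FSW}
{\sc X.-Y. Fu, Z.-J. Song and W.-J. Wang}, {\it A Walsh-quotient obstruction for Fourier frames on odd reciprocal-power Bernoulli convolutions}, arXiv:2607.10547.

\bibitem{FW}
{\sc X.-Y. Fu and W.-J. Wang}, {\it Nonexistence of frame measures for separated uniform consecutive-digit Bernoulli convolutions}, arXiv:2608.19676.

\bibitem{HuL}
{\sc T.-Y. Hu and K.-S. Lau}, {\it Spectral property of the Bernoulli convolutions}, Adv. Math. 219 (2008), 554--567.

\bibitem{H}
{\sc J. E. Hutchinson}, {\it Fractals and self-similarity}, Indiana Univ. Math. J. 30 (1981), 713--747.

\bibitem{JP}
{\sc P. Jorgensen and S. Pedersen}, {\it Dense analytic subspaces in fractal $L^2$ spaces}, J. Anal. Math. 75 (1998), 185--228.

\bibitem{LW}
{\sc C.-K. Lai and Y. Wang}, {\it Non-spectral fractal measures with Fourier frames}, J. Fractal Geom. 4 (2017), 305--327.

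\bibitem{Lu}
{\sc Z.-Y. Lu}, {\it Integer reciprocal contraction ratios of self-similar spectral measures}, arXiv:2611.38773.

\bibitem{S90}
{\sc R. Strichartz}, {\it Fourier asymptotics of fractal measures}, J. Funct. Anal. 89 (1990), 154--187.

\bibitem{S}
{\sc R. Strichartz}, {\it Mock Fourier series and transforms associated with certain Cantor measures}, J. Anal. Math. 81 (2000), 209--238.

\bibitem{W}
{\sc W.-J. Wang}, {\it Frame measure rigidity and fiber entropy for homogeneous self-similar measures}, arXiv:2611.14002.

\bibitem{WT}
{\sc Z. Wang and W. Tang}, {\it Entropy and frame measures for self-similar measures}, arXiv:2611.09190.

\end{thebibliography}

\end{document}
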